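\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newenvironment{claimproof}
  {\begin{proof}\renewcommand{\qedsymbol}{$\triangleleft$}}{\end{proof}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\val}{\operatorname{val}}

\title{Synchronous Counting with Optimal Resilience\\
and a Constant Number of States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In synchronous counting, $n$ nodes that start in arbitrary states must come to
agree on the round number modulo $c$, although $f$ of them are Byzantine. A
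deterministic algorithm needs $f<n/3$ and more than $f$ rounds. The best known
deterministic algorithms with optimal resilience use $O(\log^2 f+\log c)$ bits
of state, or messages of $O(\log f)$ bits, and it has been open whether these
quantities must grow with $f$. We show that they need not. For all $f<n/3$
there is a deterministic algorithm that stabilises in $O(f)$ rounds, and in
which every node stores and broadcasts $O(\log c)$ bits. The resilience is
optimal, and the time and the number of state bits are optimal up to constant
factors.
\end{abstract}

\section{Introduction}

A founding result of fault-tolerant computing, due to Pease, Shostak and
Lamport~\cite{PSL}, says that $n$ nodes can reach consensus in spite of $f$
Byzantine faults exactly when $f<n/3$. Consensus protocols normally assume that
the nodes know which round it is. The \emph{synchronous counting} problem, also
called self-stabilising Byzantine digital clock synchronisation, asks for this
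knowledge to be created from nothing. The nodes start in arbitrary states and
broadcast their states in every round. After some time, all correct nodes must
output the same number modulo $c$, and increase it by one in every round.
Counting is at least as hard as consensus~\cite{DHJ,LRS17}. It therefore
requires $f<n/3$, and a deterministic algorithm needs at least $f+1$ rounds to
stabilise~\cite{FL}. Rybicki has recently shown that linear time is needed even
for approximate counting~\cite{Ryb}.

Much less is known about memory and communication. Take $c=2$. With
randomisation, constantly many states are enough, at the price of exponential
time (Dolev and Welch~\cite{DW}). The deterministic algorithm of Dolev and
Hoch~\cite{DH} has optimal resilience and linear time, and uses $O(f\log f)$
bits per node. Lenzen, Rybicki and Suomela reduced this to $O(\log^2 f)$
bits~\cite[Theorem~1]{LRS17}. In a model where messages may be shorter than
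states, Lenzen and Rybicki obtained messages of $O(\log f)$ bits~\cite{LR}. The
recent algorithm of Lenzen and Loss~\cite{LL}, whose running time adapts to the
actual number of faults, has messages of $O(\log^2 n)$ bits. This leaves two
questions.
\begin{enumerate}
\item[\textbf{A.}] Is a constant number of states per node enough for
deterministic counting modulo $2$?
\item[\textbf{B.}] Are messages of $o(\log f)$ bits enough?
\end{enumerate}
The first goes back to Dolev et al.~\cite[Section~1]{DHJ}, who ask whether a
small number of states suffices without randomisation, and settle the case
$f=1$ by computer search. The absence of any non-constant lower bound is noted
in~\cite[Section~2]{LRS17}. The second is stated as open
in~\cite[Section~1.4]{LR}. We answer both positively, with no loss in
resilience or in asymptotic time.

\begin{theorem}\label{thm:main}
For all $c\ge2$ and $1\le f<n/3$ there is a deterministic algorithm for $n$
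nodes that counts modulo $c$, tolerates $f$ Byzantine nodes, stabilises in
$O(f)$ rounds, and uses $O(\log c)$ bits of state per node. The implied
constants are absolute.
\end{theorem}

A node must be able to output $c$ different values, so the number of bits is
optimal up to a constant factor. As in~\cite{DHJ,LRS17}, the transition
function of a node is an arbitrary function of the states that it receives, and
the cost of evaluating it is not counted.

The proof has three parts.
\begin{enumerate}
\item If at most one node in twenty is faulty, then nodes of constant size can
jointly hold a counter of linear range, and stabilise it in linear time
(Section~\ref{sec:few}).
\item If a third of the nodes are faulty, then constantly many emulations of
this counter can be run, so that one of them works
(Section~\ref{sec:third}).
\item This is enough to make all correct nodes listen, once, to the same
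correct node, and one such occasion stabilises the output for ever
(Section~\ref{sec:final}).
\end{enumerate}

\subparagraph*{The main difficulty.}
The usual way of lowering the fraction of faults is to let small committees
emulate virtual nodes. For $n=3f+1$ this fails. A typical committee has about a
third of faulty members, often slightly more, and then it cannot run a
consensus protocol.

Our main observation is that such a committee cannot be broken unnoticed. To
break it, almost all of its faulty members must act together and divide the
correct members into two almost equal halves. Every observer can then name
three disjoint sets, one of which is almost exactly the set of faulty members
(Lemma~\ref{lem:verdict}). This leads to a case distinction. If some fixed
fraction of the committees, however small, is not broken, then these committees
can help the others to agree. Otherwise, almost every committee has its three
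candidates. An expander lets us align the candidates across the network, and
the emulation that follows the right candidate can disregard almost all faults.
The nodes do not know which case holds or which candidate is right, so they try
all possibilities in parallel.

\subparagraph*{Techniques from earlier work.}
We use the phase king method of Berman, Garay and Perry~\cite{BGP}, with the
treatment of many values from~\cite{TC}. The plan of deriving a reliable
counter from one that works only occasionally, and of finding a leader with
recursively built counters of different speeds, is due to Lenzen, Rybicki and
Suomela~\cite{LRS15,LRS17}. Pipelining appears in~\cite{DH}, emulation by
committees in~\cite{Bracha}, and the pruning of an expander to a core
in~\cite{Upfal}. Simulating a system inside a slower, encoded copy of itself is
an idea of G\'acs~\cite{Gacs}; see also~\cite{Spielman}. We also use variants
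of crusader agreement~\cite{Dolev}, approximate agreement~\cite{DLPSW} and safe
registers~\cite{Lamport}. Identifying faulty nodes from conflicting reports is
a classical device below the threshold of one third~\cite{BDDS}, and the
limited ways in which a system can split above this threshold are studied
in~\cite{LM}.

\section{Synchronous counting}\label{sec:model}

We use the model of~\cite{LRS17}. The nodes are the elements of
$[n]=\{0,\dots,n-1\}$. An \emph{algorithm} consists of a finite set of states
and, for every node, a transition function from $n$-tuples of states to states
and an output function from states to $\Z_c$. In an execution there is a fixed
set of at most $f$ \emph{faulty} nodes, and the remaining \emph{correct} nodes
start in arbitrary states. In each round, every correct node applies its
transition function to a tuple that contains the current states of the correct
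nodes. The entries of faulty nodes are arbitrary, and may depend on the
receiver. The algorithm \emph{stabilises in $T$ rounds} if in every execution,
from round $T$ on, the correct nodes have equal outputs, which increase by one
in each round.

\subparagraph*{Phased algorithms.}
It is convenient to assume that the nodes already know the round number modulo
some constant $R$. In a \emph{phased algorithm}, the rounds are grouped into
\emph{steps} of $R$ rounds, and the transition functions may depend on the
position of the round in its step. An execution starts at the beginning of a
step, in arbitrary states. The output is a register that is written only in the
last round of a step, and we require that it eventually increases by one per
step, with the same value at all correct nodes.

\begin{lemma}\label{lem:phased}
A phased algorithm with $b$ bits of state that stabilises in $T$ steps yields
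an ordinary algorithm with $Rb$ bits of state that stabilises in $R(T+2)$
rounds.
\end{lemma}
\begin{proof}
A node keeps $R$ states of the phased algorithm, indexed by $\Z_R$. In every
round, and for every $j$, it computes its new component $j+1$ by applying the
$j$-th transition function to the components $j$ that it receives. This runs
$R$ independent executions of the phased algorithm, exactly one of which
finishes a step in any given round. The node outputs the sum of the $R$ output
registers.
\end{proof}

\subparagraph*{Three tools.}
Consider a $d$-regular multigraph on $[N]$, with loops allowed. For
$S\subseteq[N]$, let $\rho_x(S)$ be the fraction of the $d$ edges at $x$ that
lead into $S$. We call the graph a \emph{$\lambda$-expander} if
\begin{equation}\label{eq:exp}
\sum_{x\in[N]}\bigl(\rho_x(S)-|S|/N\bigr)^2\le\lambda^2|S|
\qquad\text{for all }S\subseteq[N].
\end{equation}
This holds whenever the normalised adjacency matrix has norm at most $\lambda$
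on the vectors with sum zero. Hence, for every $\lambda>0$ there is a $d$ such
that $d$-regular $\lambda$-expanders exist for all $N$; see
\cite[Chapter~21]{AB}.

\begin{lemma}\label{lem:code}
For all $\alpha>0$ and $A\ge1$ there is a finite alphabet $\Sigma$ such that
for all $N$ and $P\le AN$ there are words $h(0),\dots,h(P-1)\in\Sigma^N$, any
two of which agree in at most $\alpha N$ positions.
\end{lemma}
\begin{proof}
Random words fail with probability at most
$P^2\,2^N|\Sigma|^{-\alpha N}\le(8A^2|\Sigma|^{-\alpha})^N$.
\end{proof}

We write $h_v(x)$ for the letter of $h(x)$ at position $v$.

The third tool is the phase king method. An \emph{estimation routine} for a
group of participants takes a bit from every correct participant, and returns
to each of them a number in $[0,1]$. Any two of these numbers must differ by at
most $1/10$, and if all input bits are $b$, then all numbers must be within
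$1/10$ of $b$. By \emph{consensus} we mean that the correct participants obtain
a common bit, which is the input of one of them.

\begin{lemma}\label{lem:king}
A group of $m$ participants, not all faulty, can reach consensus with $m$ calls
to an estimation routine, each followed by one round of broadcasting a bit.
\end{lemma}
\begin{proof}
Every participant is the king once. The participants run the routine on their
current bits, and each announces whether its result $p$ is at least $1/2$. Its
new bit is $1$ if $p\ge3/4$, it is $0$ if $p\le1/4$, and otherwise it is the
announcement of the king. Unanimity is preserved. Suppose that the king is
correct. If some correct participant has $p\ge3/4$, then all have $p\ge0.65$,
and all new bits are $1$. The case $p\le1/4$ is symmetric, and in the remaining
case everybody follows the king.
\end{proof}

If at most a tenth of the participants are faulty, then broadcasting the bits
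and returning the observed fraction of ones is an estimation routine.

\section{Long counters with few faults}\label{sec:few}

In this section there are $N$ nodes, of which only a small fraction are faulty.
We build a counter whose value is too long to be stored by any node, but can be
decoded from the states of all nodes. The construction is recursive, and the
nodes of the inner levels are not synchronous. We therefore begin with a weaker
model.

\subsection{Loose executions}

In a \emph{query algorithm of size $b$}, the state of a node is a string of at
most $b$ bits. When a node \emph{acts}, it asks at most $b$ yes/no questions
about the array of all states. The questions depend on the node and its state,
and they can be arbitrary predicates. The new state is determined by the node,
its old state and the answers. Several query algorithms can be run side by
side, with questions that inspect each other's registers. Their sizes then add
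up.

\begin{definition}[Loose execution]
Time ranges over the non-negative reals. Every correct node $v$ has an unknown
phase $\varphi_v\in(0,1]$, starts in an arbitrary state, and acts at the times
$\varphi_v,\varphi_v+1,\dots$. A \emph{view at time $\tau\ge1$} is an array of
states in which every bit of a correct node shows a value that this bit had at
some moment of $[\tau-1,\tau)$. Before time $1$, every array is a view. Each
question asked at time $\tau$ is answered on some view at time $\tau$, possibly
a different one for each question. The execution is \emph{synchronous} if all
phases are $1$.
\end{definition}

In a synchronous execution, the views at integer times show the correct nodes
exactly. The goal of this section is the following theorem.

\begin{theorem}\label{thm:few}
There are integers $G\ge2$ and $C$ with the following property. For every $A$,
every power $N$ of $G$ and every $P\le AN$, there are a query algorithm of size
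$O_A(1)$ for $N$ nodes and a map $\val$ from arrays of states to $\Z_P$, such
that in every synchronous execution with at most $N/20$ faulty nodes, for some
$x_0$, all views at all integer times $t>CN$ have value $x_0+t$.
\end{theorem}

A view may mix the bits of two consecutive states. For a variable with a finite
range, this is easy to repair. To \emph{display} the variable, a node keeps one
bit per possible value, and raises the bits of the current value and of the
value before its latest act. The \emph{reading} of the variable in a view is
the least value whose bit is raised. Two consecutive displays have a raised bit
in common. Hence, at every time $\tau\ge3$, a reading at a correct node is a
value that the variable had at some moment of $[\tau-2,\tau)$. This remains
true if the bits are obtained by separate questions. Here and below, an
undefined quantity gets a fixed default value, and ties are broken in a fixed
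way.

The recursion alternates between two kinds of objects.

\begin{definition}[Pointers and clocks]
A \emph{pointer} maps arrays of states to nodes. A \emph{reign} is a time
interval of length $10^4$ in which the pointer maps all views to the same
correct node. A \emph{clock of period $\Pi$} maps arrays of states to
$\R/\Pi\Z$. It \emph{works from time $\tau_0$ with error $\sigma$} if, for some
$\theta$, it maps every view at every time $\tau\ge\tau_0$ to a point within
$\sigma$ of $\tau+\theta$.
\end{definition}

Within a question, \emph{the king} means the node designated by the pointer.

\subsection{From a reign to a clock}

We first show that a single reign establishes a permanent division of time into
rounds.

\begin{lemma}\label{lem:rounds}
Fix a pointer, and let $\mathcal B$ be a query algorithm of size $\beta$ whose
rules may depend on a round number modulo $q$. There is a query algorithm of
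size $4\beta+O_q(1)$, in which every node keeps three copies of its
$\mathcal B$-state, with the following property. Suppose that at most $N/10$
nodes are faulty and a reign begins at time $\tau_0$. Then there is
$\theta\in[\tau_0,\tau_0+3000]$ such that for every $i\ge0$, in the interval
$[\theta+800i,\theta+800(i+1)]$:
\begin{enumerate}
\item the correct nodes carry out one round of $\mathcal B$, with a common
round number that increases with $i$; the questions are put to the first
copies, in views where these show the states of the correct nodes before the
round;
\item in every view, at least two of the three copies are \emph{clean}, which
means that the copy shows the states of all correct nodes before the round, or
the states of all correct nodes after it.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M=1600q$. A node has three \emph{timers} with values in $\Z_M$, called
main, shadow and proposal, and a private counter modulo $40$. It displays the
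shadow, the proposal and the counter. Put $r_1=20$, $r_2=10$ and $r_3=0$. A
point $z$ of the circle $\R/M\Z$ has \emph{grade $g$} in a view if each of the
arcs
\[
[z-70-r_g,\ z+r_g]\qquad\text{and}\qquad[z-r_g,\ z+70+r_g]
\]
contains more than $gN/10$ of the $N$ readings of shadows. In every act, a node
increments its timers and its counter, and then applies these rules.
\begin{enumerate}
\item[(a)] If its own counter is $15$ and it finds an integer of grade $2$,
then it sets its proposal to such an integer.
\item[(b)] If the king's counter reads one of $0,\dots,9$, then it copies its
main timer to its shadow.
\item[(c)] If the king's counter reads one of $20,\dots,29$, then it reads the
king's proposal $p$. It \emph{refuses} if it finds that some integer has grade
$3$ and that $p$ does not have grade $1$. Otherwise it moves its main timer
towards $p$ along a shortest arc, until the distance is at most $25$.
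\end{enumerate}
This takes $O(M)$ bits and questions.

The \emph{offset} of a timer is its value minus the time of the latest act of
its node. It changes only through rules (a)--(c). In the analysis, we also
subtract $\tau$ from every reading and every point considered at time $\tau$.
With this convention, a reading of a correct timer at time $\tau$ is within $3$
of an offset that the timer had during $[\tau-2,\tau)$.

\begin{claim}
There is a point $z$ such that from time $\tau_0+103$ on, the offsets of all
correct main timers and shadows lie in the arc $H=[z-28,z+28]$.
\end{claim}
\begin{claimproof}
Let $t\in[\tau_0+3,\tau_0+43]$ be a time when the king's counter becomes $0$.
Rule (b) is not applied in $[t+12,t+40]$, so the offsets of correct shadows are
constant there. Consider two views from $[t+14,t+40]$. Their readings of a
correct shadow differ by at most $6$, and at most $N/10$ shadows are faulty.
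Hence, if a point has grade $g+1$ in one of these views, then every point
within distance $4$ of it has grade $g$ in the other.

Let $z$ be the offset of the king's proposal after time $t+15$. Every correct
node applies rule (c) in $(t+20,t+32)$, and none applies it in $[t+32,t+60]$.
We show that nobody refuses. If some node finds an integer of grade $3$, then
some integer had grade $2$ in all views at time $t+15$. Thus the king chose a
proposal that had grade $2$ in some view, and so every reading of this proposal
has grade $1$. It follows that all correct main timers have offsets in $H$
throughout $[t+32,t+60]$. By rule (b), so do the shadows throughout
$[t+50,t+60]$.

We continue by induction on the later acts, with no assumption on the king. In
every view, the readings of correct shadows lie in $[z-31,z+31]$, so their
median has grade $3$. Therefore a node moves only towards a point $p$ that has
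grade $1$ in some view. Both arcs of such a point contain a correct reading.
Since $M\ge1600$, this forces $p\in[z-51,z+51]$. A move that starts in $H$ and
stops at distance $25$ from $p$ stays in $H$. Rule (b) clearly preserves the
claim.
\end{claimproof}

A node takes a \emph{turn} with index $j\in\Z_{8q}$ if its main timer, just
after the increment, lies in $[200j+50,200j+150)$, and its previous turn had
another index. Let \emph{slot} $i$ be the set of times $\tau$ with
$\tau+z\in[200i,200i+200)$, where $z$ is lifted to a real number. By the claim,
a turn in slot $i$ has index $i$ and happens when
$\tau+z\in[200i+22,200i+178]$. Moreover, the condition on the timer holds at
every act with $\tau+z\in[200i+78,200i+122)$. So, after one complete slot,
every correct node takes exactly one turn per slot, and turns from different
slots are at least $44$ time units apart.

A round consists of four slots. In the turn with index $4j$, a node asks the
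questions of $\mathcal B$ for round number $j$, and writes its new
$\mathcal B$-state to a buffer. In the next three turns it writes the buffer to
the first, second and third copy. After one complete round the three copies are
equal, and this happens before time $\tau_0+3000$. An interval of length $1$
contains turns from at most one slot, and both assertions follow.
\end{proof}

Once there are rounds, a king can also set a long counter.

\begin{lemma}\label{lem:counter}
Fix a pointer and $P\le AN$. There are a query algorithm of size $O_A(1)$ and a
map $\val$ to $\Z_P$ with the following property. Consider a synchronous
execution with at most $N/10$ faulty nodes, in which the same correct node is
the king in three consecutive rounds. After these rounds, $\val$ does not
depend on the entries of faulty nodes, and it increases by one in every round.
\end{lemma}
\begin{proof}
Take a code $h$ from Lemma~\ref{lem:code} with $\alpha=1/10$. A node $v$ has
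two letters $a_v,a'_v$ and a flag. The \emph{score} of $x\in\Z_P$ in $a$ is the
number of nodes $u$ that show $a_u=h_u(x)$, and similarly in $a'$. In each
round, $v$ performs the following updates simultaneously.
\begin{itemize}
\item It copies $a_v$ to $a'_v$, and raises its flag if and only if some value
has score at least $0.8N$ in $a$.
\item If some value has score at least $0.9N$ in $a'$, or the king's flag is
raised, then it sets $a_v=h_v(x+1)$, where $x$ has the highest score in $a'$.
Otherwise it sets $a_v=h_v(0)$.
\end{itemize}
After the first round, the flag of a correct node refers to the present
contents of $a'$. Suppose that the king is correct. If its flag is raised, then
some $x$ has score at least $0.7N$ in $a'$ in every view, every other value has
score at most $0.4N$, and all correct nodes write letters of $h(x+1)$. If its
flag is not raised, then no view contains a score of $0.9N$, and all correct
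nodes write letters of $h(0)$.

Thus, after the three rounds, the correct nodes hold letters of some $h(x)$ in
$a$ and of some $h(x')$ in $a'$. From then on, every round replaces $(x,x')$ by
$(x'+1,x)$, whoever the king is. Let $\val$ be the sum of the values with the
highest scores in $a$ and in $a'$.
\end{proof}

\begin{lemma}\label{lem:clock}
Fix a pointer and $P\le AN$. There are a query algorithm of size $O_A(1)$ and a
clock of period $800P$ which, in every loose execution with at most $N/10$
faulty nodes, works with error $1600$ from the end of any reign.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:rounds} to the algorithm of Lemma~\ref{lem:counter}. The
reign contains the first three rounds. Afterwards, in round $i$, a clean copy
has value $x_0+i$ or $x_0+i+1$, for a fixed $x_0$. The clock picks a copy whose
value is at cyclic distance at most one from the value of another copy, and
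returns $800$ times this value. One of these two copies is clean, so the value
lies between $x_0+i-1$ and $x_0+i+2$.
\end{proof}

\subsection{From clocks to a reign}

The next lemma adapts the leader pointers of~\cite{LRS15}.

\begin{lemma}\label{lem:speeds}
Let $w>10^4+2\sigma$ be an integer, and let $\ell_i=(K+2)^iwN$. Given $K$
clocks with periods $K\ell_1,\dots,K\ell_K$, one can define a pointer such
that, if more than half of the clocks work from time $\tau_0$ with error
$\sigma$, then some reign ends by time $\tau_0+(K+2)^{K+1}wN$.
\end{lemma}
\begin{proof}
Let $x_i\in[0,K\ell_i)$ be the value of clock $i$. We say that clock $i$ votes
for clock $1+\lfloor x_i/\ell_i\rfloor$. The pointer finds the clock $j$ with
the most votes, and returns $\lfloor x_j/w\rfloor\bmod N$.

Fix a working clock $j$. Since $\ell_i-2\sigma>(K+1)\ell_{i-1}$, a working
clock $i$ votes for $j$ throughout an interval of length $(K+1)\ell_{i-1}$,
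which recurs with period $K\ell_i$. So every interval of length $(K+1)\ell_i$
after $\tau_0$ contains such an interval. Start from
$[\tau_0,\tau_0+(K+1)\ell_K]$ and apply this for $i=K,\dots,1$, shrinking the
interval arbitrarily when clock $i$ does not work. We reach an interval of
length $(K+1)\ell_0\ge2wN$ in which $j$ wins the vote in all views. Within it,
every node is designated in all views for $10^4$ consecutive time units.
\end{proof}

\subsection{Compression}

Alternating the last two lemmas would cost a constant number of bits on every
level of the recursion. The following lemma makes these costs decrease
geometrically. It is essential that the slowdown $D$ does not depend on the
algorithm that is compressed.

\begin{lemma}\label{lem:compress}
There are positive integers $D,b_0,T_0$ with the following property. For every
query algorithm $\mathcal B$ of size $\beta$ for $N/128$ nodes, there are a
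query algorithm of size at most $\beta/2+b_0$ for $N$ nodes, and a decoding map
from its arrays of states to those of $\mathcal B$. Every loose execution of
the new algorithm with at most $N/20$ faulty nodes determines a loose execution
of $\mathcal B$ in which at most a fraction $1/80$ of the nodes are faulty, and
every view at a time $\tau\ge T_0$ decodes to a view at time $(\tau-T_0)/D$.
\end{lemma}

\begin{proof}
Take a $d$-regular $\frac1{40}$-expander on $[N]$, and partition its vertices
into classes of size $128$, one for each node of $\mathcal B$. The
\emph{committee} of a class has one \emph{seat} for every edge at every vertex
of the class, held by the other end of that edge. So a committee has $m=128d$
seats, and every node holds $d$ seats, for which it runs separate programs. A
committee is \emph{good} if at most $m/10$ of its seats are held by faulty
nodes. Apply~\eqref{eq:exp} to the set of faulty nodes. By convexity, the class
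of a bad committee contributes at least $128/400$ to the sum, which is at most
$N/32000$. Hence at most a fraction $1/80$ of the committees are bad. They are
the faulty nodes of $\mathcal B$.

Regard a committee as a system of $m$ nodes. Its $i$-th seat displays a counter
that is incremented in every act, and has the $i$-th period required by
Lemma~\ref{lem:speeds} for $m$ nodes, $m$ clocks and error $3$. In a good
committee, this gives a reign within constant time. By Lemma~\ref{lem:rounds},
the committee can then follow a cyclic program of $q$ rounds, which we now
describe.

The committee has three registers of $\beta$ bits, called \emph{current},
\emph{answers} and \emph{next}. Let $k$ be a constant to be fixed below, and
let $s=\lceil2\beta/(km)\rceil+m$. Each register is padded and cut into $k$
chunks of $sm/2$ bits. A chunk is stored as a Reed--Solomon codeword of length
$m$ and dimension $m/2$ over the field with $2^s$ elements, one letter per
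seat. This code corrects $m/10$ errors. The decoding map of the lemma decodes,
for every committee, each of the three copies of \emph{current}, and takes the
bitwise majority. The cycle is as follows.
\begin{enumerate}
\item The chunks of \emph{answers} are filled one after another. For each bit
of the chunk, a seat asks one question: it decodes \emph{current}, finds the
corresponding question of $\mathcal B$, and evaluates it on the decoded view.
The committee runs consensus on all bits of the chunk in parallel
(Lemma~\ref{lem:king}), and every seat stores its letter of the result. This
takes $2m+1$ rounds per chunk.
\item The chunks of \emph{next} are filled in the same way, with the new state
of $\mathcal B$ determined by \emph{current} and \emph{answers}.
\item In one \emph{update round}, \emph{next} is copied to \emph{current}. One
idle round follows.
\end{enumerate}
Thus $q=2k(2m+1)+2$, and we put $D=800q$.

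The program of a seat has size at most $(3k+C_m)s$, where $C_m$ accounts for
the work on a single chunk and depends only on $m$. Choose $k=C_m$, so that $q$
and $D$ are absolute constants. The size per node is then at most
$d\cdot16ks+O(1)=\beta/4+O(1)$.

Let $T_0$ be a constant time by which every good committee has performed a
complete cycle. By consensus, its register \emph{current} consists of codewords
from then on. We let the corresponding node of $\mathcal B$ act at the start of
each update round; these moments are $D$ apart. Two of the three copies are
always clean. Therefore a bit of a good committee, decoded from a view at time
$\tau$, has its true value outside update rounds, and its old or new value
during an update round. In either case this is a value that the bit had during
$[\tau-801,\tau)$. This proves the assertion on views.

Finally, consider an act of $\mathcal B$ at time $\tau$. By consensus, each of
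its answers was obtained by some correct seat, at a time in
$[\tau-D+1600,\tau]$. So it is the answer on an array whose correct bits come
from $[\tau-D,\tau)$, as required in a loose execution.
\end{proof}

\subsection{The recursion}

\begin{proposition}\label{prop:pointer}
There are integers $G\ge2$, $b$ and $C$ such that for every power $N$ of $G$
there are a query algorithm of size at most $b$ for $N$ nodes and a pointer,
for which every loose execution with at most $N/20$ faulty nodes has a reign
within $[0,CN]$.
\end{proposition}
\begin{proof}
Take $D,b_0,T_0$ from Lemma~\ref{lem:compress}, and put
\[
K=2D,\qquad G=128K,\qquad w=16000D,\qquad C=2T_0+2(K+2)^{K+1}w .
\]
Let $b_1$ be the size given by Lemma~\ref{lem:clock} for $A=20K(K+2)^KG$, and
let $b=b_1+2b_0$. For $N=1$ there are no faults, and the pointer is constant.

Let $N>1$. Define an algorithm $\mathcal B$ for $N/128$ nodes by dividing them
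into $K$ groups of $N/G$ nodes. Group $i$ runs the algorithm from the induction
hypothesis, together with that of Lemma~\ref{lem:clock} for
$P_i=20K(K+2)^iN$. Compress $\mathcal B$ by Lemma~\ref{lem:compress}. The
result has size at most $(b+b_1)/2+b_0=b$.

In the execution of $\mathcal B$, at least three quarters of the groups have at
most a fraction $1/20$ of faulty nodes, and their clocks work from time $CN/G$.
Compose the clocks with the decoding map, and multiply their values by $D$. We
obtain $K$ clocks with periods $800DP_i=K(K+2)^iwN$. Most of them work with
error $1600D$ from time $T_0+DCN/G\le T_0+CN/2$. Lemma~\ref{lem:speeds} now
gives a reign that ends by time $CN$.
\end{proof}

Theorem~\ref{thm:few} follows by running the algorithm of
Lemma~\ref{lem:counter} with this pointer.

\section{Committees with a third of faulty members}\label{sec:third}

We return to the model of Section~\ref{sec:model}. In this section $n=3f+1$ is
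sufficiently large, and exactly $f$ nodes are faulty. We prove that most
correct nodes can follow a common long counter, provided that they are allowed
to follow a few false ones as well.

\begin{proposition}\label{prop:list}
There is an absolute constant $\kappa$ such that for every $A$ and $P\le An$
there is a phased algorithm with $O_A(1)$ bits of state and $O_A(1)$ rounds per
step, with the following property. In the first round of each step, every node
computes, without storing it, a list of at most $\kappa$ elements of $[P]$. In
every execution there are a step $t_0=O_A(n)$ and a set $U$ of at least $0.6n$
correct nodes such that for all $i\in[P]$, the number $i$ is in the list of
every node of $U$ in step $t_0+i$.
\end{proposition}

\subsection{Splits and verdicts}

Fix $0<\eps<1/100$. Consider a set $Z$ of $M$ seats, each held by some node,
and let $t=(1/3+\eps)M$. Suppose that the set $F$ of seats held by faulty nodes
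has size at most $t$. The \emph{distance} between two sets is the size of their
symmetric difference.

A \emph{poll} in $Z$ takes two rounds. First, every seat broadcasts an input
bit. Second, every seat broadcasts its \emph{row}, which is the vector of $M$
bits that it received. A row \emph{votes} for $b$ if at least $M-t$ of its
entries are $b$. Any node, whether or not it has a seat in $Z$, can observe the
second round. Its \emph{outcome} is $b$ if at least $M-t$ of the rows that it
receives vote for $b$, and $1/2$ if there is no such $b$.

If all correct seats have input $b$, then all correct observers have outcome
$b$. Call the poll a \emph{split} if at least $M-2t$ correct rows vote for $0$
and at least $M-2t$ correct rows vote for $1$. If it is not a split, then $0$
and $1$ cannot both be outcomes of correct observers, so any two of their
outcomes differ by at most $1/2$.

\begin{example}[Three equal parts]
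Let $Z$ consist of three equal parts $Z_0,Z_1,F$, where the seats of $Z_b$ have
input $b$. If the faulty seats send $b$ to $Z_b$, then the poll is a split. In
the second round, however, everybody sees that $Z_0$ and $Z_1$ contradict each
other about all of $F$. An observer may be unable to tell which of the three
parts is lying, but it learns that the faults are concentrated in one of them.
\end{example}

Every split is close to this example. To state this, consider the $M$ rows
received by one observer.

\begin{definition}[Verdict]
An \emph{explanation} is a set $H\subseteq Z$ of size at most $t$ such that the
rows of the seats outside $H$ agree on all columns outside $H$. A
\emph{verdict} is a triple of pairwise disjoint subsets of $Z$ such that every
explanation is within distance $6\eps M$ of one of them.
\end{definition}

\begin{lemma}\label{lem:verdict}
In a split, a verdict exists for every correct observer. In any poll, every
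verdict of a correct observer consists of one set within distance $6\eps M$ of
$F$, and two sets that contain at most $6\eps M$ elements of $F$ each.
\end{lemma}
\begin{proof}
The set $F$ is always an explanation. The second assertion follows from this
and from disjointness.

For the first, let $Z_b$ be the set of correct seats whose rows vote for $b$.
We show that $(Z_0,Z_1,F)$ is a verdict. Let $H$ be an explanation, and note
that $t-(M-2t)=3\eps M$. If $H$ contains some $Z_b$, then it is within distance
$3\eps M$ of it. Otherwise $H$ misses a seat of $Z_0$ and a seat of $Z_1$. The
rows of these two seats differ in at least $M-2t$ columns, and all these
columns lie both in $H$ and in $F$. Hence $H$ is within distance $6\eps M$
of~$F$.
\end{proof}

\subsection{Blocks, districts and replicas}

We now describe the algorithm for Proposition~\ref{prop:list}. Let $d$ be the
degree of a family of $\frac1{40}$-expanders, let $r$ satisfy
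$(1-1/800)^r\le1/20$, and put
\[
\eps=\frac1{600(d+1)},\qquad J=40r,\qquad \zeta=\frac1{100(d+1)J}.
\]
Let $N$ be the least power of $G$ with $N\ge n/\eps$, so that $N=O(n)$. We use
three graphs on $[N]$, all of constant degree:
\begin{itemize}
\item the \emph{seating graph}, an $m$-regular $(\eps\sqrt\zeta/3)$-expander;
\item the graph $\Gamma$, a $d$-regular $\frac1{40}$-expander;
\item the \emph{helper graph}, a $\frac1{4000}$-expander.
\end{itemize}

The \emph{block} $Q_x$ has one seat for each of the $m$ edges at $x$ in the
seating graph. If the edge leads to $y$, then the seat is held by node
$y\bmod n$. Different blocks have different seats, and a node holds at most
$m\lceil N/n\rceil=O(1)$ seats. Let $F_x$ be the set of faulty seats in $Q_x$.
The block is \emph{balanced} if $|F_x|/m$ is within $\eps$ of $1/3$. For
$n\ge1/\eps$, the set of those $y$ for which $y\bmod n$ is faulty has density
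within $2\eps/3$ of $1/3$. So, by~\eqref{eq:exp}, at most $\zeta N$ blocks are
unbalanced.

The \emph{district} $Z_x$ is the union of $Q_x$ and the blocks of the
neighbours of $x$ in $\Gamma$. We call $x$ \emph{typical} if all these blocks
are balanced. At most $N/(100J)$ vertices are not typical. The analysis of
polls applies to the district of a typical vertex, and there
$6\eps|Z_x|\le m/100$.

Every seat of $Q_x$ stores three subsets of $Z_x$, its \emph{suspect sets}. It
observes all polls held in $Z_x$. If a verdict exists for it in some poll of a
step, then at the end of the step it replaces its suspect sets by one such
verdict. Otherwise it keeps them.

Block $Q_x$ emulates node $x$ of the algorithm from Theorem~\ref{thm:few},
which we call the \emph{virtual algorithm}. Every seat runs four
\emph{replicas} of the virtual node: a \emph{plain} one, and one for each
suspect set. A replica has a \emph{selection rule}, which in each round, given
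the received states, picks one replica at every seat. It listens only to the
replicas that it picks. It also has a procedure that is meant to be an
estimation routine within its block. We describe these for the two kinds of
replicas in the next two subsections. In one step, a replica does the
following.
\begin{enumerate}
\item For every block, it takes the bitwise majority of the virtual states of
the selected replicas. This gives an array of virtual states. It contributes
$\val$ of this array to the list of its node, and stores the answers of its
virtual node's questions on this array.
\item It runs the protocol of Lemma~\ref{lem:king} in its block on each answer,
and computes the new virtual state.
\item It runs the same protocol on each bit of the new virtual state.
\end{enumerate}
When the suspect sets are replaced, the replica of each new set inherits the
virtual state from the replica of the closest old set. The lists have length at
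most $4m\lceil N/n\rceil$, which is bounded independently of $A$. Put
$T=CN+2P+2$.

\begin{lemma}\label{lem:emulate}
Let $X\subseteq[N]$ be a set of at least $0.95N$ vertices with balanced blocks.
Suppose that in each of $T$ consecutive steps, one can designate a \emph{true}
replica at every correct seat of these blocks, so that:
\begin{enumerate}
\item[(i)] every true replica selects the true replica at each of these seats;
\item[(ii)] among the true replicas of one block, the procedure is an
estimation routine;
\item[(iii)] the true replica of a seat passes its virtual state to the true
replica of the next step.
\end{enumerate}
Then the conclusion of Proposition~\ref{prop:list} holds for some $t_0$ among
these steps.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:king}, the true replicas of a block reach consensus in items
2 and 3. So they have a common virtual state from the end of the first step on.
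They are a majority in their block, and hence all true replicas read this state
correctly. Every agreed answer is the answer on the array of some true replica.
Thus the common states form a synchronous execution of the virtual algorithm,
with faulty set $[N]\setminus X$. By Theorem~\ref{thm:few}, within the $T$
steps all true replicas contribute $0,1,\dots,P-1$ in the same $P$ consecutive
steps. There are at least $0.95(2/3-\eps)Nm$ seats with true replicas, and a
node holds at most $(1+\eps)Nm/n$ seats. So these seats belong to at least
$0.6n$ nodes.
\end{proof}

Fix an execution. Call a typical vertex $x$ \emph{quiet} if no poll in $Z_x$ is
a split during the steps $1,\dots,T$, and \emph{informed} otherwise. We
distinguish two cases, according to whether at least $N/200$ vertices are
quiet.

\subsection{Many quiet vertices}

A plain replica selects the plain replica at every seat. The \emph{helpers} of
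$x$ are its neighbours in the helper graph, counted with multiplicity. In the
estimation procedure of $Q_x$, every plain replica holds a multiple of $1/J$ in
$[0,1]$, initially its input bit. The following is repeated $r$ times.
\begin{enumerate}
\item The replicas broadcast their numbers. For every helper $y$, every seat of
$Z_y$ takes a median of the $m$ numbers that it receives.
\item The district $Z_y$ holds $J$ polls. In the $j$-th poll, the input of a
seat says whether its median is at least $j/J$.
\item Every replica averages its outcomes over all polls and all helpers, and
rounds the result to the nearest multiple of $1/J$.
\end{enumerate}
Each seat takes part in a bounded number of polls per step, so the bounds on
memory and on the length of a step are respected.

\begin{lemma}\label{lem:quiet}
If at least $N/200$ vertices are quiet, then the assumptions of
Lemma~\ref{lem:emulate} hold in the steps $1,\dots,T$.
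\end{lemma}
\begin{proof}
Let $X$ be the set of those $x$ for which $Q_x$ is balanced, at most a fraction
$1/J$ of the helpers are not typical, and at least a fraction $1/400$ of the
helpers are quiet. Each of these conditions excludes at most $N/100$ vertices:
the first since $\zeta\le1/100$, the second by Markov's inequality, and the
third by~\eqref{eq:exp}. Let the plain replicas be the true ones. Only (ii)
needs a proof.

Let $x\in X$, and suppose that the numbers of the correct replicas lie in
$[a,b]$, where $a$ and $b$ are multiples of $1/J$. As these replicas are a
majority, the medians of all correct seats lie in $[a,b]$. For a typical
helper, the polls with $j\le aJ$ have outcome $1$, and those with $j>bJ$ have
outcome $0$. So the average of its $J$ outcomes lies in $[a,b]$ for every
correct observer. For a quiet helper, the averages of two correct observers
differ by at most $(b-a)/2$.

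Consequently, the new numbers lie within $2/J$ of $[a,b]$, and any two of them
differ by at most $(1-1/800)(b-a)+2/J$. After $r$ repetitions, any two differ
by at most $1/20+2r/J=1/10$. If all inputs were equal, then the numbers have
moved by at most $1/20$.
\end{proof}

\subsection{Few quiet vertices}

Consider the replica of a suspect set $H$ at a seat of $Q_x$. Its estimation
procedure has one round: the replicas broadcast their bits, and it returns the
fraction of ones among the replicas that it selects at the seats of
$Q_x\setminus H$.

For the selection rule, the replica has to find the suspect sets in distant
blocks that correspond to its own. The following notions refer to the states
that it receives in the present round. Let $y,z$ be adjacent in $\Gamma$. A
pair of sets $H_y\subseteq Q_y$ and $H_z\subseteq Q_z$ is \emph{endorsed by
$y$} if more than half of the seats of $Q_y$ have a suspect set whose
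intersections with $Q_y$ and $Q_z$ are within distance $m/50$ of $H_y$ and
$H_z$, respectively.

\begin{definition}[Atlas]
An \emph{atlas} is a family $(H_y)_{y\in S}$, with $S\subseteq[N]$ and
$H_y\subseteq Q_y$, in which every $y\in S$ has at least $0.9d$ edges of
$\Gamma$ to vertices $z\in S$ such that $(H_y,H_z)$ is endorsed by $y$. It is
\emph{anchored} if $x\in S$ and $H_x$ is within distance $m/50$ of $H\cap Q_x$.
\end{definition}

For each $y$, the replica picks an anchored atlas whose domain contains $y$, if
there is one. At each seat of $Q_y$, it selects the replica of the suspect set
whose intersection with $Q_y$ is closest to $H_y$. Atlases are recomputed in
every round, and are never stored.

\begin{lemma}\label{lem:informed}
If fewer than $N/200$ vertices are quiet, then the assumptions of
Lemma~\ref{lem:emulate} hold in the steps $T+1,\dots,2T$.
\end{lemma}
\begin{proof}
At most $N/100$ vertices are not informed. We first discard a few more.

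\begin{claim}
There is a set $X$ of at least $0.98N$ informed vertices, each of which has at
least $0.9d$ edges of $\Gamma$ into $X$.
\end{claim}
\begin{claimproof}
Start with the set of uninformed vertices, say $k\ge1$ of them, and keep adding
a vertex that has more than $0.1d$ edges into the current set. Suppose that the
set reaches size $2k$, so that its density is at most $0.02$. Each of the $k$
added vertices then contributes at least $0.08^2$ to~\eqref{eq:exp}, while the
right side is $2k/1600$. This is impossible. So the process stops earlier, and
we let $X$ be the complement of the final set.
\end{claimproof}

Let $y$ be informed. By Lemma~\ref{lem:verdict}, every correct seat of $Q_y$
has installed a verdict by the end of step $T$, and it can only replace it by
another verdict. So, in each later step, one of its suspect sets is within
distance $m/100$ of the set of faulty seats of $Z_y$. We call this set
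\emph{accurate}. The other two contain at most $m/100$ faulty seats each. In
the blocks of $X$, let the true replicas be those of the accurate sets.

A balanced block has at least $0.33m$ faulty seats. Hence the old suspect set
closest to a new accurate set is the old accurate set, which proves (iii).

For (i), fix a true replica in $Q_x$, and a round. Call a subset of $Q_y$
\emph{right} if it is within distance $0.03m$ of $F_y$.

\begin{claim}
The family $(F_y)_{y\in X}$ is an anchored atlas. In every anchored atlas
$(H_y)_{y\in S}$, the set $H_y$ is right for all $y\in S\cap X$.
\end{claim}
\begin{claimproof}
An informed vertex $y$ endorses $(F_y,F_z)$ for each neighbour $z$, thanks to
the accurate sets of its correct seats. This gives the first assertion.

Suppose that an informed $y$ endorses $(H_y,H_z)$. Some correct seat of $Q_y$
has a suspect set that witnesses this. If this set is accurate, then $H_y$ and
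$H_z$ are both right. If not, then each of them contains at most $0.03m$ faulty
seats, and neither is right.

Divide $S\cap X$ into two parts, according to whether $H_y$ is right. Every
$y\in S\cap X$ has at least $0.8d$ edges to vertices $z\in S\cap X$ such that
it endorses $(H_y,H_z)$. By the previous paragraph, these edges stay in the
part of $y$. A non-empty part has more than $N/2$ elements, since otherwise
each of its vertices would contribute at least $0.3^2>1/1600$
to~\eqref{eq:exp}. So one of the parts is empty. As the atlas is anchored,
$H_x$ is right, and the claim follows.
\end{claimproof}

Thus, for every $y\in X$, the replica uses a right set $H_y$. At a correct seat
of $Q_y$, the intersection of the accurate set with $Q_y$ is within distance
$0.04m$ of $H_y$. For the other two suspect sets this distance is at least
$0.29m$. This proves (i).

For (ii), let $V=Q_x\setminus F_x$, and let $W=Q_x\setminus H$ for an accurate
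set $H$. The uniform distributions on $V$ and $W$ have total variation distance
at most $|V\mathbin{\triangle}W|/|V|\le1/66$. So, by (i), every true replica
returns a number within $1/66$ of the fraction of ones among the inputs of the
true replicas of its block.
\end{proof}

Lemmas~\ref{lem:emulate}, \ref{lem:quiet} and~\ref{lem:informed} together prove
Proposition~\ref{prop:list}.

\section{From lists to counting}\label{sec:final}

We keep the assumptions on $n$ and $f$ from the previous section. We would like
the common counter to name one king after another, but the false entries of the
lists may name other kings at the same time. We first force the false entries
to behave like counters. Then we allow only a sparse set of values to name
kings, so that a few counters can rarely interfere with each other.

\begin{lemma}\label{lem:sparse}
Let $L=256\kappa n$, with $n$ sufficiently large. There is a set
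$S\subseteq\{L,\dots,2L-1\}$ of size $n$ such that
$|S\cap(S+e)|\le n/(16\kappa)$ for every integer $e\ne0$.
\end{lemma}
\begin{proof}
Include every number independently with probability $1/(128\kappa)$. The
expected size is $2n$. For fixed $e$, the pairs $\{x,x+e\}$ in the interval
form two matchings. In each of them, the number of pairs contained in $S$ is
binomial with mean at most $n/(64\kappa)$. By Chernoff's bound it exceeds
$n/(32\kappa)$ with probability $2^{-\Omega(n)}$, and $|S|<n$ has probability
$2^{-\Omega(n)}$ as well. Take a union bound over the $O(n)$ relevant values of
$e$, and remove the surplus elements.
\end{proof}

\begin{lemma}\label{lem:leader}
There is a phased algorithm with $O(1)$ bits of state and $O(1)$ rounds per
step, in which every node computes a \emph{king} in the last round of each
step, such that in one of the first $O(n)$ steps all correct nodes compute the
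same correct king.
\end{lemma}
\begin{proof}
Run the algorithm of Proposition~\ref{prop:list} with $P=2L$. Fix a bijection
between $S$ and the nodes, and take a code $h$ of length $n$ from
Lemma~\ref{lem:code} with $\alpha=1/(100\kappa)$. Every node $v$ stores a set
$Y_v$ of at most $\kappa$ letters. A node regards $x\in[P]$ as
\emph{supported} if it sees $h_u(x)\in Y_u$ for at least $0.6n$ nodes $u$. In
the first round of each step, $v$ sets
\[
Y_v=\{h_v(x)\mid x\text{ is in the list of }v,\text{ and }x=0
\text{ or }x-1\text{ is supported}\}.
\]
In the last round, it takes as its king the node that corresponds to the least
supported element of~$S$.

Let $\Lambda_t$ be the set of those $x$ for which, after step $t$, at least
$n/4$ correct nodes $u$ have $h_u(x)\in Y_u$. Since $0.6n-f\ge n/4$, every
value that a correct node finds supported by these sets is in $\Lambda_t$.

\begin{claim}
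For all $t$ we have $|\Lambda_t|<8\kappa$ and
$\Lambda_{t+1}\subseteq\{0\}\cup(\Lambda_t+1)$.
\end{claim}
\begin{claimproof}
There are at most $\kappa n$ pairs $(u,a)$ with $u$ correct and $a\in Y_u$.
Every $x\in\Lambda_t$ accounts for at least $n/4$ of them, and two values share
at most $\alpha n$. So $8\kappa$ values would account for at least
$2\kappa n-32\kappa^2\alpha n>\kappa n$ pairs.

In step $t+1$, correct nodes write only letters of values from
$\{0\}\cup(\Lambda_t+1)$. There are at most $8\kappa$ such values, so any other
value matches at most $8\kappa\alpha n<n/4$ correct nodes.
\end{claimproof}

Take $t_0$ and $U$ from Proposition~\ref{prop:list}. By induction on $i$, every
$v\in U$ puts $h_v(i)$ into $Y_v$ in step $t_0+i$. Hence all correct nodes find
$i$ supported at the end of this step.

Call $i\in S$ \emph{spoiled} if, at the end of step $t_0+i$, some correct node
also finds another $x\in S$ supported. In this case $x\in\Lambda_{t_0+i}$. As
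$x\ge L>i-L$, we can apply the claim $i-L$ times, and get
$x-(i-L)\in\Lambda_{t_0+L}$. So $x-i$ is a non-zero element of the set
$\Lambda_{t_0+L}-L$, which does not depend on $i$ and has fewer than $8\kappa$
elements. By Lemma~\ref{lem:sparse}, fewer than $n/2$ elements of $S$ are
spoiled. Since $f<n/2$, some unspoiled $i$ corresponds to a correct node, and
step $t_0+i$ is as required.
\end{proof}

It remains to use this one good step. Only here do we need the exact bound
$n>3f$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n=3f+1$, since any further node can set its output to one
plus the most frequent output among the first $3f+1$ nodes. We may assume that
$f$ exceeds any given constant, since for all $f<n/3$ there is an algorithm
with $O(\log^2f+\log c)$ bits that stabilises in $O(f)$
rounds~\cite[Theorem~1]{LRS17}. Finally, we may assume that exactly $f$ nodes
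are faulty, since a smaller faulty set can be enlarged while any two given
correct nodes stay outside it.

Run the algorithm of Lemma~\ref{lem:leader}. Every node $v$ has an output
register $x_v\in\Z_c$, and in the last three rounds of each step it also does
the following.
\begin{enumerate}
\item If it sees the same value in at least $n-f$ registers $x_u$, then it sets
$y_v$ to this value. Otherwise it sets $y_v=\bot$.
\item If it sees a value other than $\bot$ in at least $f+1$ registers $y_u$,
then it sets $z_v$ to this value, and it is \emph{confident} if it sees the
value at least $n-f$ times. Otherwise it sets $z_v=0$ and is not confident.
\item If it is confident, then it sets $x_v=z_v+1$. Otherwise it sets
$x_v=z_k+1$, where $k$ is its king.
\end{enumerate}
If the correct nodes begin a step with equal outputs, then all of them are
confident and increment the output, whatever their kings are.

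Consider the step with a common correct king. Two sets of $n-f$ nodes share a
correct node, so the correct registers $y_v$ contain at most one value other
than $\bot$. If some correct node is confident, then at least $n-2f=f+1$
correct nodes hold this value. All correct nodes, including the king, then set
$z_v$ to it. If no correct node is confident, then all of them follow the king.
In both cases the step ends with equal outputs.

We have obtained a phased algorithm with $O(\log c)$ bits and $O(1)$ rounds per
step, which stabilises in $O(f)$ steps. Lemma~\ref{lem:phased} turns it into an
ordinary algorithm.
\end{proof}

\section{Further questions}

By Theorem~\ref{thm:main}, there is a least number $s$ such that $s$ states
suffice for counting modulo $2$ whenever $f<n/3$. The case $n=4$ shows that
$s\ge3$~\cite{DHJ}, while our upper bound is enormous. We have also made no
attempt to keep the transition functions simple, and we do not know how small
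the circuits that compute them can be.

Two other questions concern the combination of our bounds with those
of~\cite{LR,LL}. When messages may be shorter than states, one can ask for
messages of constant length and stabilisation in $O(f+\log c)$ rounds also for
growing $c$. By~\cite[Theorem~2]{LR}, the case $c=\Theta(f)$ would give
self-stabilising firing squads with messages of constant length and linear
response time. One can also ask whether a constant number of states is
compatible with a stabilisation time that is linear in the actual number of
faults.

\end{document}
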